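\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{THEOREM}
\newtheorem{Lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{assu}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\h}{\mathsf{h}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\eb}{E_{\rm b}}
\newcommand{\Hh}{\widehat H}
\newcommand{\sh}{\hat s}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Condensation of Fermion Pairs]{Bose--Einstein Condensation of Fermion Pairs\\ in the Attractive Hubbard Model}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the attractive Hubbard model on the cubic lattice at low density. Whenever the attraction binds two particles, we prove that the ground state and the low temperature Gibbs states have off-diagonal long-range order, uniformly in the volume. The fraction of particles in the pair condensate tends to one as the density goes to zero. The order parameter is that of Gross--Pitaevskii theory, with a coupling constant determined by four-body scattering. No BCS approximation is made.
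\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Introduction}

Superconductivity and fermionic superfluidity are attributed to the condensation of pairs \cite{BCS}. Its signature in an exact many-body state is off-diagonal long-range order of the two-particle density matrix \cite{Y1}. The picture is simplest when two fermions bind and the gas is dilute. The bound pairs should then form a weakly repelling Bose gas and condense. This is the Bose--Einstein side of the crossover described by Leggett \cite{Leg} and by Nozi\`eres and Schmitt-Rink \cite{NSR}, whose standard lattice model is the attractive Hubbard model.

Hainzl and Seiringer \cite{HS} established this picture within BCS theory. Assuming essentially only a two-body bound state, they derived the Gross--Pitaevskii (GP) functional from the BCS functional. Later work treats the dynamics \cite{HSch}, the direct and exchange energies \cite{BHS}, and domains with boundary \cite{FLS}. All these results concern quasi-free states. It is pointed out in \cite{HS} that a derivation from a many-body Hamiltonian is missing, and that the approximation gives the wrong interaction between pairs, which should come from a four-body problem \cite{PSS}.

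For the many-body problem in the thermodynamic limit one has to prove the breaking of a continuous symmetry. Reflection positivity does this at half filling, for hard-core bosons \cite{KLS} and for fermions with $\pi$-flux and an explicit pair hopping term \cite{Koma}. For the Hubbard model itself, pair order is known in certain excited states \cite{Y2} and on bipartite lattices with unequal sublattices \cite{SQ}. For dilute gases of elementary bosons, condensation was proved in the GP limit in \cite{LSe}, and two recent preprints \cite{OA} treat hard spheres in the thermodynamic limit. None of these results covers a dilute Fermi gas.

Here we prove pair condensation for the attractive Hubbard model on $\Z^3$, at fixed small density and in arbitrarily large volume. As in \cite{HS}, our assumption on the interaction is that it has a bound state. In particular, we do not expand around infinite coupling, and we assume nothing about three or more particles.

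Our starting point is the Lee--Yang property of the model in a pairing field. Such a theorem was recently proved by Rayudu, Misawa, Zhao and Takahashi \cite{RMZT}. The main new step is a way of passing from this property and from order on the healing length to order at all distances.

\subsection{The Hubbard Hamiltonian}

Let $\Delta f(x)=\sum_{|e|=1}(f(x+e)-f(x))$ be the lattice Laplacian, where $|\cdot|$ is the graph distance. Two fermions of opposite spin attract each other with strength $U$ when they occupy the same site.

\begin{assu}\label{as}
The operator $-2\Delta-U\delta_0$ on $\ell^2(\Z^3)$ has a negative eigenvalue $-\eb$. Equivalently, $U>U_c=2/(-\Delta)^{-1}(0,0)\approx 7.91$.
\end{assu}

Let $\varphi>0$ be the normalized eigenfunction, and put $\h=-\Delta+\eb/2$. Then
\begin{equation}\label{phi}
2\h\varphi=U\varphi(0)\delta_0 .
\end{equation}
Thus $\varphi$ decays exponentially and has a positive Fourier transform.

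On the fermionic Fock space over the torus $\Lambda=(\Z/L\Z)^3$, let $n_{x\sigma}=c^*_{x\sigma}c_{x\sigma}$, $\mathcal N=\sum n_{x\sigma}$ and $b_x=c_{x\dn}c_{x\up}$. The Hamiltonian is
\begin{equation}
H=H^0-\frac\mu2\,\mathcal N,\qquad
H^0=\sum_{x,y,\sigma}\h(x,y)c^*_{x\sigma}c_{y\sigma}-U\sum_x b_x^*b_x .
\end{equation}
Here $\mu$ is the chemical potential of a pair, measured from the bound state energy. Small $\mu>0$ will correspond to low density. We write $\langle\,\cdot\,\rangle$ for the Gibbs state at inverse temperature $\beta$. For $\beta=\infty$ this is the normalized trace over the ground states.

\subsection{The Coupling Constant}

Let $H_k$ be the $k$-particle Hamiltonian defined by $H^0$ on the infinite lattice $\Z^3$. For two particles of each spin it acts on functions of $(x_1,x_2;y_1,y_2)$ that are antisymmetric in the $x_i$ and in the $y_j$, as
\[
H_4=\h_{x_1}+\h_{x_2}+\h_{y_1}+\h_{y_2}-U\sum_{i,j}\delta_{x_i,y_j}.
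\]
Two pairs at rest are described by the bounded function $W_0=\det[\varphi(x_i-y_j)]$. Their zero energy scattering state and the coupling constant are
\begin{equation}\label{defg}
W=\lim_{T\to\infty}e^{-TH_4}W_0,\qquad
g=2U\sum_{x,y}\varphi(x)\varphi(y)\,W(0,x;0,y).
\end{equation}
Lemma~\ref{lem:g} shows that the limit exists and that $g>0$.

If $W$ is replaced by $W_0$, then $g$ becomes $4\int\widehat\varphi(p)^4\,\h(p)\frac{dp}{(2\pi)^3}-2U$. Up to normalization, the first term is the lattice version of the constant in \cite{HS}, and the second is the direct term included in \cite{BHS}. The passage from $W_0$ to $W$ accounts for the four-body correlations that quasi-free states miss.

\subsection{Main Results}

\begin{Theorem}\label{thm:main}
Let Assumption~\ref{as} hold. For small $\mu>0$ there are $L_0(\mu)<\infty$ and $\eta(\mu)$, with $\eta(\mu)\to0$ as $\mu\to0$, such that the following holds for all $L\ge L_0(\mu)$ and all $\beta\in[L_0(\mu),\infty]$. The density satisfies
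\begin{equation}\label{density}
\Big|\langle n_{x\sigma}\rangle-\frac\mu g\Big|\le\eta(\mu)\,\mu .
\end{equation}
For all $x,y,x',y'\in\Lambda$ with $|x-y|,|x'-y'|\le\mu^{-1/2}$,
\begin{equation}\label{odlro}
\Big|\langle c^*_{x\up}c^*_{y\dn}c_{y'\dn}c_{x'\up}\rangle-\frac\mu g\,\varphi(x-y)\varphi(x'-y')\Big|\le\eta(\mu)\,\mu .
\end{equation}
\end{Theorem}

The distance between $x$ and $x'$ is not restricted, and $\eta$ does not depend on $L$. For each sufficiently small fixed $\mu>0$ we therefore have
\[
\liminf_{L\to\infty}\ \min_{x,x'\in\Lambda}\,\langle b_x^*b_{x'}\rangle>0,
\]
both at zero and at sufficiently low positive temperature.

The condensation is complete in the dilute limit. Let $B=L^{-3/2}\sum\varphi(x-y)c_{y\dn}c_{x\up}$ be the operator that annihilates a pair at rest. Then \eqref{density} and \eqref{odlro} give
\[
\langle B^*B\rangle=\tfrac12\langle\mathcal N\rangle\,(1+o(1))\qquad(\mu\to0),
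\]
uniformly in the volume.

One can also integrate \eqref{density} in $\mu$, starting from the fact that $H_k\ge0$ (Lemma~\ref{lem:gap}). In the thermodynamic limit the ground state energy of $H$ per site is then $-\frac{\mu^2}{2g}(1+o(1))$. The leading term is the minimum of the GP energy density $-\mu|\psi|^2+\frac g2|\psi|^4$.

The function $L_0$ comes from a compactness argument, so we obtain no quantitative bound on the critical temperature. We also do not treat continuum models or the range $U\le U_c$.

\subsection{Outline of the paper}

Section~\ref{sec:LY} contains the Lee--Yang theorem and the inequalities we draw from it. In Section~\ref{sec:few} we use it to control the few-body problem. Section~\ref{sec:loc} derives the GP equation on the healing length $\mu^{-1/2}$, in the presence of weak pairing fields.

Long-range order is proved in Section~\ref{sec:lro}. The response to a twist of the phase of a pairing field is a Dirichlet form. Since the modulus of the order parameter is rigid, the forms belonging to different fields are related by an approximate resolvent identity. In three dimensions this prevents the phase stiffness from first becoming small at a large distance.

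The letters $C$ and $c$ stand for positive constants, which may depend on $U$ and change from line to line.

\section{Lee--Yang Estimates}\label{sec:LY}

Until the last paragraph of the paper, $\beta$ is finite. For $f\in\ell^2(\Lambda)$ let $b(f)=\sum_{x,y}\overline{f(x)}f(y)c_{y\dn}c_{x\up}$. Then $e^{\zeta b(f)}=1+\zeta b(f)$ and
\begin{equation}\label{polar}
c_{y\dn}c_{x\up}=\frac14\sum_{j=0}^3 i^{-j}\,b(\delta_x+i^j\delta_y).
\end{equation}
For $z,w\in\C^\Lambda$ put $H(z,w)=H-\sum_x(z_xb_x+w_xb_x^*)$.

\begin{Theorem}\label{thm:LY}
Let $\mathcal T$ be a finite product of factors $e^{-\tau H(z,w)}$ with $\tau\ge0$, $e^{\zeta_ib(f_i)}$ and $e^{\zeta_jb(f_j)^*}$. Then $\Tr\mathcal T$ and the vacuum expectation $\langle0|\mathcal T|0\rangle$ are nonzero whenever all the variables $z_x$, $w_x$, $\zeta_i$, $\zeta_j$ have positive real part.
\end{Theorem}

This is a version, with insertions, of the theorem in \cite{RMZT}. We include a proof of the form we need. The interaction is handled by a contraction in the manner of \cite{Asano,LSo}.

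\begin{proof}
For a matrix $A$ let $\Omega_A=\exp(\sum A_{xy}c^*_{x\up}c^*_{y\dn})|0\rangle$. Let $\mathcal S$ consist of the nonzero multiples of the $\Omega_A$ with $A+A^*>0$. The matrices with this property are closed under sums, adjoints and inverses. Hence $\langle\Omega_{A'},\Omega_A\rangle=\det(1+A'^*A)$ never vanishes on $\mathcal S$.

The free semigroup acts on $A$ by a real congruence. With $P=|f\rangle\langle f|$ we also have
\[
e^{\zeta b(f)^*}\Omega_A=\Omega_{A+\zeta P},\qquad
e^{\zeta b(f)}\Omega_A=\det(1+\zeta PA)\,\Omega_{(A^{-1}+\zeta P)^{-1}} .
\]
For $\re\zeta\ge0$ all these operators and their adjoints preserve $\mathcal S$. They therefore preserve the set $\mathcal L\supset\mathcal S$ of vectors that are orthogonal to no element of $\mathcal S$.

We claim that $e^{\tau Ub_x^*b_x}=1+tb_x^*b_x$, with $t>0$, preserves $\mathcal L$ as well. For $\Omega\in\mathcal S$ and $\Phi\in\mathcal L$, the polynomial
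\[
p(z,w)=\langle\Omega,(1+wb_x^*)(1+zb_x)\Phi\rangle=p_0+p_1z+p_2w+p_3zw
\]
has no zeros with $\re z,\re w\ge0$. Suppose that $p_0+tp_3=0$, so that $p_3\neq0$. If $p_1p_2\ne0$, then $p(z,t/z)=0$ at both roots of $p_1z^2=-tp_2$, and one of them has $\re z\ge0$. If $p_1=0$, then $p$ vanishes at $w=t/(z+p_2/p_3)$, and $\re w>0$ for large $z>0$. The case $p_2=0$ is symmetric. Each case is a contradiction, which proves the claim.

It follows that the Trotter approximants of $\mathcal T$ have nonzero matrix elements between elements of $\mathcal S$. The vacuum lies in the closure of $\mathcal S$. The trace is the expectation in $\Omega_A$ on two copies of $\Lambda$, with $\mathcal T$ acting on the first copy and $A=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. This vector lies in the closure too. Both functions in the theorem are positive when all variables vanish, so Hurwitz's theorem completes the proof.
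\end{proof}

We use Hurwitz's theorem without further mention when some variables lie on the boundary of their half-planes. By gauge invariance, the half-planes for the annihilation operators may be rotated by a common angle, provided those for the creation operators are rotated by its negative.

Let $s_x=b_x/M$, where $M>0$ will be fixed in Section~\ref{sec:loc}. For a \emph{source} $\lambda\in\C^\Lambda$, let $\omega_\lambda$ be the Gibbs state of
\[
H_\lambda=H-\tfrac12\sum_x(\bar\lambda_xs_x+\lambda_xs_x^*).
\]
For a state $\omega$ we write $\|A\|_\omega=\omega(A^*A)^{1/2}$. Define
\[
F(\lambda)=\frac1\beta\log\frac{\Tr e^{-\beta H_\lambda}}{\Tr e^{-\beta H}},\qquad
m_x(\lambda)=\omega_\lambda(s_x),\qquad
v_x(\lambda)=\|s_x-m_x\|^2_{\omega_\lambda}.
\]
The function $F$ is convex, and $dF=\re\sum_x m_x\,d\bar\lambda_x$. For real $\lambda$ and $f$, the transverse susceptibility $\chi_\lambda$ is given by
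\[
\chi_\lambda f=\partial_t\im m(\lambda+itf)\big|_{t=0}.
\]
It is a symmetric matrix, with $\langle f,\chi_\lambda f\rangle=\partial_t^2F(\lambda+itf)|_{t=0}$.

\begin{Lemma}\label{lem:ineq}
\begin{itemize}
\item[(a)] $F(\lambda)\le F(|\lambda|)$. If $\re\lambda\ge0$, then $\re m(\lambda)\ge0$, and hence $F(\lambda+\lambda')\ge F(\lambda)$ for $\lambda'\ge0$.
\item[(b)] For $\lambda>0$ we have $\chi_\lambda(x,y)\ge0$, $\chi_\lambda\lambda=m(\lambda)$, and
\[
\omega_\lambda(s_xs_y)\le m_xm_y\le\omega_\lambda(s_x^*s_y).
\]
\item[(c)] For $\lambda>0$, $f>0$ and $t\in\R$, we have $F(\lambda+itf)\le F(\lambda)+\frac12t^2\langle f,\chi_\lambda f\rangle$.
\item[(d)] Let $\lambda>0$ and let $f$ be real with $|f|\le\lambda$. Then $m_x(\lambda+itf)$ and $v_x(\lambda+itf)$ extend analytically to $|t|<1$. On $|t|\le\frac12$ they are bounded in terms of $\|s_x\|_{\omega_\lambda}$ alone. The extension of $v_x$ is even, and it is non-negative on both the real and the imaginary axis.
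\end{itemize}
\end{Lemma}

Inequalities of this type for classical spins go back to \cite{New,DN}.

\begin{proof}
Let $Z(z,w)=\Tr e^{-\beta H(z,w)}$, and let $\omega_{z,w}$ be the corresponding normalized functional.

(a) Expand $Z$ in powers of $U$, $z$ and $w$. A term vanishes unless it contains equally many $b$ and $b^*$. In that case the two spins can be separated without a change of sign, and the term is the square of a real trace. This is Lieb's spin reflection positivity \cite{Lieb}. Thus $Z$ has non-negative Taylor coefficients, which gives the first claim. The second holds because $1+\zeta\omega_{z,w}(b_x)\ne0$ for $\re\zeta>0$.

(b) Rotate the half-planes by $\pi/2$. The last argument then gives $\im\omega_{z,w}(b_x)\le0$ if all $z_y$ lie in the upper and all $w_y$ in the lower half-plane. At positive $z$ and $w$ the function $\omega_{z,w}(b_x)$ is real, and so
\[
\partial_{z_y}\omega_{z,w}(b_x)\le0\le\partial_{w_y}\omega_{z,w}(b_x).
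\]
This shows $\chi_\lambda(x,y)\ge0$. The same reasoning, with an inserted factor $1+\zeta b_x$ or $1+\zeta b_x^*$ near $\zeta=0$, yields
\begin{equation}\label{ray}
\omega_{z,w}(b_xb_y)\le\omega_{z,w}(b_x)\omega_{z,w}(b_y),\qquad
\omega_{z,w}(b_x^*b_y)\ge\omega_{z,w}(b_x^*)\omega_{z,w}(b_y)
\end{equation}
for all positive $z$ and $w$. Differentiating $m(e^{i\alpha}\lambda)=e^{i\alpha}m(\lambda)$ gives $\chi_\lambda\lambda=m$.

(c) Take $z=(\lambda-itf)/2M$ and $w=(\lambda+itf)/2M$ with $t\in\C$. Transposition exchanges $z$ and $w$, so $Z$ is an even function of $t$. It is entire and of exponential type. By the rotated theorem it has no zeros with $\re t\ne0$. Hadamard's theorem gives $Z(t)=Z(0)\prod_j(1+t^2/t_j^2)$ with real $t_j$, and (c) follows.

(d) Take $z$ and $w$ as in (c). For $|t|<1$, the functions $\omega_{z,w}(s_x)$, $\omega_{z,w}(s_x^*)$ and $\omega_{z,w}((1+s_x^*)s_x)/\omega_{z,w}(1+s^*_x)$ are analytic with non-negative real part. On $|t|\le\frac12$ each is therefore at most three times its value at $0$ in modulus. The extension of $v_x$ is $\omega_{z,w}(s_x^*s_x)-\omega_{z,w}(s_x^*)\omega_{z,w}(s_x)$. It is even by transposition. For real $t$ it is a variance, and for imaginary $t$ we use \eqref{ray}.
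\end{proof}

Let $p(\zeta)=\sum_{j\le2n}p_j\zeta^j$ be a real polynomial with $p_0=1$ and no zeros in $\re\zeta>0$. It is a product of $n$ factors $1+a\zeta+a'\zeta^2$ with $a,a'\ge0$. Hence
\begin{equation}\label{coef}
p_{2n}\le p_2^{\,n}.
\end{equation}

\begin{Lemma}\label{lem:mom}
Let $|\im\lambda|\le\re\lambda$, $\omega=\omega_\lambda$ and $A_i=b(f_i)$. Then $\|A_1\cdots A_n\|_\omega\le C_n\prod_i\|A_i\|_\omega$.
\end{Lemma}

\begin{proof}
We may assume $\|A_i\|_\omega=1$. The half-planes can be rotated by any angle less than $\pi/4$. Thus the polynomial
\[
\omega\big((1+\zeta A_i)(1+\zeta A_j)\big)=(1+r_1\zeta)(1+r_2\zeta)
\]
has no zeros with $|\arg\zeta|<3\pi/4$. This means $|\im r_l|\le\re r_l$. Since $\re(r_1+r_2)\le2$, we obtain $|\omega(A_iA_j)|=|r_1r_2|\le2$. Also $|\omega(A_i^*A_j)|\le1$. Now apply \eqref{coef} to $\omega\big(\prod_i(1+\zeta A_i^*)\prod_i(1+\zeta A_i)\big)$.
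\end{proof}

\section{Few-Body Estimates}\label{sec:few}

In this section we work on $\Z^3$. A configuration $\bx$ lists the positions and spins of $k$ particles. We write $|\bx-\bx'|$ for the least total displacement in a matching of $\bx$ with $\bx'$ that preserves spin.

\begin{Lemma}\label{lem:heat}
For $T\ge0$ and $\tau=1+T$,
\begin{equation}\label{heat}
|e^{-TH_k}(\bx,\bx')|\le C_k\,\tau^{-3k/4}\,e^{-|\bx-\bx'|/(2\sqrt\tau)}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $p_T(x)=\langle0|b_xe^{-TH^0}b_0^*|0\rangle$. Its Fourier transform at $K\in[-\pi,\pi]^3$ is $\langle\delta_0,e^{-TH_2(K)}\delta_0\rangle$, where
\[
H_2(K)=\sum_{j=1}^34\big(1-\cos(K_j/2)\cos p_j\big)+\eb-U\delta_0
\]
and $p$ is the relative momentum. We have $H_2(K)\ge c|K|^2$. Near $K=0$ this follows from perturbation theory for the isolated eigenvalue $0$. Elsewhere it follows from the Perron--Frobenius theorem, since the hopping amplitudes are smaller than at $K=0$. For real $|\kappa|\le1$ the Hermitian part of $H_2(K+i\kappa)$ is then at least $c|K|^2-C|\kappa|^2$. A shift of the contour gives
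\begin{equation}\label{pT}
0\le p_T(x)\le C\tau^{-3/2}e^{-|x|/\sqrt\tau}.
\end{equation}

Next let $P_T=\langle0|b_{x_1}\cdots b_{x_n}e^{-TH^0}b^*_{x_1'}\cdots b^*_{x_n'}|0\rangle$ with $T>0$. For $a_i,a_j'>0$, apply \eqref{coef} to
\[
\langle0|\prod_i(1+\zeta a_ib_{x_i})\,e^{-TH^0}\prod_j(1+\zeta a_j'b^*_{x_j'})|0\rangle .
\]
This is allowed by Theorem~\ref{thm:LY} in the limit $L\to\infty$, and it gives
\[
P_T\prod_ia_ia_i'\le\Big(\sum_{i,j}a_ia_j'\,p_T(x_i-x_j')\Big)^n .
\]
By duality for the assignment problem, we can choose $a$ and $a'$ such that every summand is at most $1$, with equality along some permutation $\pi$. Hence $P_T\le n^{2n}\prod_ip_T(x_i-x'_{\pi(i)})$.

Finally, the expansion in powers of $U$ writes the kernel of $e^{-TH_k}$ as
\begin{equation}\label{dyson}
\int A(\bx_\up,\bx'_\up)\,A(\bx_\dn,\bx'_\dn)\,d\varrho(A).
\end{equation}
Here $\varrho$ is a positive measure on products of occupation numbers and free propagators for spinless fermions. By the Cauchy--Schwarz inequality, \eqref{dyson} is bounded by the geometric mean of the two quantities $P_T$ formed from $\bx_\up,\bx_\up'$ and from $\bx_\dn,\bx_\dn'$. With \eqref{pT} this proves \eqref{heat}.
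\end{proof}

For two particles of each spin, let $d(\bx)$ be the distance from $\bx$ to the set of configurations with two doubly occupied sites.

\begin{Lemma}\label{lem:gap}
We have $H_k\ge0$ for all $k$. For odd $k$, $\|e^{-TH_k}\|_{\ell^\infty\to\ell^\infty}\le C_ke^{-c_kT}$. For two particles of each spin,
\begin{equation}\label{heat4}
|e^{-TH_4}(\bx,\bx')|\le Ce^{-cT-c|\bx-\bx'|}+C\tau^{-3}e^{-c|\bx-\bx'|/\sqrt\tau-c\,d(\bx')}.
\end{equation}
In particular, this last semigroup is bounded on $\ell^\infty$, uniformly in $T$.
\end{Lemma}

\begin{proof}
By \eqref{heat} and Schur's test, $\|e^{-TH_k}\|$ grows at most polynomially. Thus $H_k\ge0$.

We show by induction that $\inf\operatorname{spec}H_k>0$ for odd $k$. This is clear for $k=1$. For $k\ge3$, let $\Pi$ be the projection onto configurations of diameter at most $R$. A configuration of large diameter splits into two distant clusters, one of which is odd. The IMS localization formula and the induction hypothesis therefore give $H_k+\Pi\ge c>0$ for large $R$. On the other hand, by \eqref{heat},
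\[
\|\Pi e^{-TH_k/2}\|^2=\|\Pi e^{-TH_k}\Pi\|\le C_R\,\tau^{3/2-3k/4}\to0\qquad(T\to\infty).
\]
A Weyl sequence $\Phi_n$ at energy $0$ would thus satisfy $\Pi\Phi_n\to0$, which is impossible.

A strictly positive bounded operator of finite range has a heat kernel bounded by $e^{-cT-c|\bx-\bx'|}$, by the Combes--Thomas argument \cite{CT}. This gives the claim for odd $k$.

For $k=4$, let $\Pi$ be the projection onto $d(\bx)\le R$. If $d(\bx)$ is large, there is an isolated cluster that is odd or consists of two equal spins. Hence $\widetilde H=H_4+\Pi\ge c>0$ for large $R$. Insert \eqref{heat} and the Combes--Thomas bound for $\widetilde H$ into
\[
e^{-TH_4}=e^{-T\widetilde H}+\int_0^Te^{-(T-t)H_4}\,\Pi\,e^{-t\widetilde H}\,dt .
\]
This yields \eqref{heat4}.
\end{proof}

\begin{Lemma}\label{lem:g}
The limit $W$ in \eqref{defg} exists uniformly, $H_4W=0$, and $g>0$.
\end{Lemma}

\begin{proof}
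By \eqref{phi}, $H_4W_0$ decays exponentially in the diameter of the configuration. So \eqref{heat} gives
\[
|e^{-TH_4}H_4W_0(\bx)|\le C\tau^{-3/2}e^{-c\operatorname{diam}(\bx)/\sqrt\tau}.
\]
Integration in $T$ shows that the limit exists, that $H_4W=0$, and that $W-W_0\to0$ as $\operatorname{diam}(\bx)\to\infty$. In particular $W\neq0$.

Regard $W$ as a kernel acting on antisymmetric functions $\xi\in\ell^1(\Z^3\times\Z^3)$. The kernel $W_0$ is positive semidefinite because $\widehat\varphi>0$. By \eqref{dyson}, so is $W$. With $\mathsf K=\h_{x_1}+\h_{x_2}$, the equation $H_4W=0$ reads
\[
\mathsf KW+W\mathsf K=U\sum_zn_zWn_z .
\]
Suppose that $W\xi=0$. Taking the expectation in $\xi$ gives $Wn_z\xi=0$ for all $z$, and then the equation gives $W\mathsf K\xi=0$. So the null space of $W$ is invariant under $\mathsf K$ and all $n_z$. If it were nontrivial, it would contain one occupation basis vector, and hence all of them. This contradicts $W\ne0$.

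It remains to note that $g=\frac U2\langle\xi,W\xi\rangle$ for $\xi=\delta_0\otimes\varphi-\varphi\otimes\delta_0\ne0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: Local Structure}\label{sec:loc}

Let $\eps$ be a small parameter, and set
\[
\mu=\nu\eps^2\ \text{ with }|\nu|\le1,\qquad M=\frac{\varphi(0)\,\eps}{\sqrt g},\qquad
D=\frac12\sum_x\varphi(x)\varphi(x+e_1)>0 .
\]
A source is called \emph{weak} if $|\lambda_x|\le\eps^4/g$ and $|\im\lambda_x|\le\re\lambda_x$ for all $x$.

From now on we consider sequences $\eps\to0$, along which all other data may vary, and we pass to subsequences freely. An error that is $o(1)$ along every such sequence is uniformly small.

\begin{Theorem}\label{thm:loc}
There is a function $L_1(\eps)\ge\eps^{-4}$ such that the following holds for $L,\beta\ge L_1(\eps)$, weak $\lambda$ and $\omega=\omega_\lambda$, as $\eps\to0$.
\begin{itemize}
\item[(a)] $\max_x\|s_x\|_\omega\le2$. If $\|\lambda\|_\infty=o(\eps^4)$, then $\max_x\|s_x\|_\omega\le1+o(1)$.
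\item[(b)] $\omega(n_{x\sigma})=g^{-1}\eps^2(\|s_x\|_\omega^2+o(1))$. For $|x-y|\le1/\eps$,
\[
\|s_x-s_y\|_\omega\le C\sqrt{\eps|x-y|},\qquad
\|c_{y\dn}c_{x\up}-\eps g^{-1/2}\varphi(x-y)s_x\|_\omega\le C\eps^{3/2}.
\]
\item[(c)] Let $\nu$ be fixed, and let $\frac g2\eps^{-4}\lambda$ converge uniformly to a constant $\mathsf j$. Let $\mathsf m(X)$ and $\mathsf v(X)$, $X\in\R^3$, be locally uniform limits of $m_x$ and $v_x$ at $x=x_\eps+\lfloor X/\eps\rfloor$, for arbitrary centers $x_\eps$. Then, in the sense of distributions on $\R^3$,
\begin{equation}\label{GP}
\big|-D\Delta\mathsf m+(|\mathsf m|^2-\nu)\,\mathsf m-\mathsf j\big|\le C\,\mathsf v^{3/4}.
\end{equation}
\item[(d)] If $\nu=1$, $\lambda=0$ and $\|s_0\|_\omega\to1$, then $\|s_x-s_0\|_\omega\to0$ for $|x|=O(1/\eps)$.
\end{itemize}
\end{Theorem}

The limits in (c) exist along subsequences, by (a) and (b).

\begin{proof}
\emph{Step 1: Reduction to ground states.} For the moment we consider only states with $\max_x\|s_x\|_\omega\le2$. At fixed $\eps$, let $\mathcal G_\eps$ be the set of their weak-$*$ limits as $L,\beta\to\infty$, with $\nu$ and $\lambda$ converging pointwise. These are ground states on $\Z^3$ for the limiting parameters, and they are invariant under spin rotations.

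By compactness we can choose $L_1(\eps)$ so that each of our Gibbs states, centered at any point, is close to an element of $\mathcal G_\eps$ in the following sense. The two states agree within $\eps^{10}$ on all monomials of degree at most $4$ in the ball of radius $\eps^{-2}$. Their values of $\nu$ agree within $\eps^{10}$, and the limiting source takes values within $\eps^{10}$ of the range of $\lambda$. It thus suffices to prove (a)--(d) in $\mathcal G_\eps$.

Step 6 will show that $\|s_x\|_\omega<\frac32$ in $\mathcal G_\eps$. Hence $\max_x\|s_x\|_\omega$ cannot equal $2$ in a Gibbs state. This maximum is continuous on the connected set of parameters $(\nu,\lambda)$. At $\nu=-1$ and $\lambda=0$ we have $H\ge\frac12\eps^2\mathcal N-CL^2$ by Lemma~\ref{lem:gap}, while $\omega(H)\le CL^3/\beta$. So the maximum is less than $2$ there, if $L_1$ is large. It is therefore less than $2$ for all parameters, and our restriction is justified.

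Now fix $\omega\in\mathcal G_\eps$. Let $\Psi$ be its GNS vector and $\Hh\ge0$ its Hamiltonian, so that $\Hh A\Psi=[H_\lambda,A]\Psi$. Lemma~\ref{lem:mom} holds for $\omega$. So does its two-time version,
\begin{equation}\label{twotime}
\|b_xe^{-t\Hh}b_y\Psi\|\le C\|b_x\Psi\|\,\|b_y\Psi\|\qquad(t\ge0).
\end{equation}
Indeed, the real time correlation functions of the Gibbs states converge to those of $\omega$, by the Lieb--Robinson bound. Their analytic continuations are uniformly bounded, so the imaginary time correlation functions converge too. By Theorem~\ref{thm:LY}, the proof of Lemma~\ref{lem:mom} then applies with $e^{-t\Hh}$ between the factors $1+\zeta A_i$.

\emph{Step 2: A priori bounds.} Let $\Psi_k(\bx)=c_{x_k\sigma_k}\cdots c_{x_1\sigma_1}\Psi$. We view $\Psi_k$ as a bounded vector-valued function, on which $H_k$ acts through the variable $\bx$. Computing the commutator gives
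\begin{equation}\label{hier}
(\Hh+H_k)\Psi_k(\bx)=U\sum_{i=1}^kn_{x_i,-\sigma_i}\Psi_k(\bx)+\tfrac12k\mu\Psi_k(\bx)+J_k(\bx).
\end{equation}
The term $J_k$ comes from the source. It satisfies $\|J_k\|\le C_k\eps^3\sup\|\Psi_{k-2}\|$, with the convention $\Psi_{-1}=\Psi_0=\Psi$. We claim that
\begin{equation}\label{apriori}
\|\Psi_k(\bx)\|\le C_k\,\eps^{\lceil k/2\rceil}.
\end{equation}

For odd $k$, Lemma~\ref{lem:gap} shows that $(\Hh+H_k)^{-1}=\int_0^\infty e^{-t\Hh}e^{-tH_k}dt$ is bounded in the supremum norm. For $k=1$ the right side of \eqref{hier} is $O(\eps)$, since $\|n_{x,-\sigma}c_{x\sigma}\Psi\|=\|b_x\Psi\|\le2M$. This proves the case $k=1$.

For even $k$ and equally many spins of each kind, \eqref{apriori} now follows from \eqref{polar} and Lemma~\ref{lem:mom}. At fixed positions, the Gram matrix of the vectors $\Psi_k$ in the spin variables commutes with $SU(2)$. Its norm is thus attained at $S^z=0$, which gives the bound for all spins. The remaining odd cases follow from \eqref{hier}.

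Call a vector $\Xi$ \emph{dilute} if $\|\Xi\|\le C$ and $\sup_{x,\sigma}\|c_{x\sigma}\Xi\|\le C\eps$. Moving the creation operator in \eqref{hier} onto $\Xi$, we find
\begin{equation}\label{weak}
|\langle\Xi,(\Hh+H_{2n})\Psi_{2n}(\bx)\rangle|\le C\eps^{n+2}\qquad\text{for dilute }\Xi .
\end{equation}

\emph{Step 3: The pair wave function.} Put $\psi_x=b_x\Psi/\varphi(0)$ and $\Psi_2(x,y)=c_{y\dn}c_{x\up}\Psi$. The vectors $\eps^{-1}e^{-t\Hh}\psi_z$ are dilute, uniformly in $t\ge0$. To see this, let $\Phi_t(x)=c_{x\sigma}e^{-t\Hh}\psi_z$. Then $\Phi_0=O(\eps^2)$, and \eqref{twotime} gives $\partial_t\Phi_t=-(\Hh+\h)\Phi_t+O(\eps^2)$. Hence $\Phi_t=O(\eps^2)$.

Let $G_t(x)=e^{-t\h}(x,0)>0$. Inverting $\Hh+\h_x+\h_y$ in \eqref{hier}, we obtain
\begin{equation}\label{renew}
\Psi_2(x,y)=U\varphi(0)\int_0^\infty\sum_zG_t(x-z)G_t(y-z)\,e^{-t\Hh}\psi_z\,dt+\mathcal R(x,y).
\end{equation}
Here $\|\mathcal R\|\le C\eps^2$, and by \eqref{weak} also $|\langle e^{-t\Hh}\psi_z,\mathcal R\rangle|\le C\eps^4$ for all $t$ and $z$.

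By \eqref{phi}, $P(dt,z)=UG_t(z)^2dt$ is a probability measure on $(0,\infty)\times\Z^3$. It has exponential tails. Define
\[
\psi^N_x=\int P^{*N}(dt,z)\,e^{-t\Hh}\psi_{x+z}.
\]
Iterating \eqref{renew} at $x=y$ gives $|\langle e^{-t\Hh}\psi_z,\psi_x-\psi_x^N\rangle|\le CN\eps^4$. Both $\psi_x$ and $\psi^N_x$ are averages of the vectors $e^{-t\Hh}\psi_z$. Therefore
\[
\|\psi_x-\psi_x^N\|^2\le CN\eps^4 .
\]

The measure $P$ dominates a multiple of the uniform measure on $[1,2]\times\{0,1\}^3$. Consequently, a unit shift in $z$ changes $P^{*N}$ by $O(N^{-1/2})$ in total variation. Moreover, the total time under $P^{*N}$ is at least $cN$, except with probability $O(1/N)$. Since $\|(1-e^{-t\Hh})e^{-t'\Hh}\|\le t/t'$, it follows that
\[
\|\psi^N_x-e^{-t\Hh}\psi^N_y\|\le C\eps\Big(\frac{|x-y|}{\sqrt N}+\frac{1+t}N\Big).
\]
With $N=\lceil(1+|x-y|+\sqrt t)/\eps\rceil$ we arrive at
\begin{equation}\label{holder}
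\|\psi_x-e^{-t\Hh}\psi_y\|\le C\eps^{3/2}\big(1+|x-y|+\sqrt t\big)^{1/2}.
\end{equation}
Insert this into \eqref{renew}, and then use \eqref{hier}. The result is
\begin{equation}\label{pair}
\Psi_2(x,y)=\varphi(x-y)\psi_x+O(\eps^{3/2}),\qquad\Hh\psi_x=O(\eps^{3/2}).
\end{equation}

We also have
\begin{equation}\label{quasi}
c_{x\up}\Psi=\sum_y\varphi(x-y)\,c^*_{y\dn}\psi_x+O(\eps^{3/2}),
\end{equation}
and the same formula with the spins exchanged and a minus sign. Indeed, apply $\Hh+\h_x$ to $c_{x\up}\Psi$ and to the sum. By \eqref{hier}, \eqref{holder}, \eqref{pair} and \eqref{phi}, both results equal $U\varphi(0)c^*_{x\dn}\psi_x+O(\eps^{3/2})$.

The squared norm of the sum in \eqref{quasi} is $\|\psi_x\|^2+O(\eps^4)$. Together with \eqref{holder} and \eqref{pair}, this proves (b).

\emph{Step 4: A smeared pair operator.} Fix $0\le\vartheta\in C_c^\infty(\R^3)$ with integral $1$. Let $\ell=\eps^{-19/20}$ and $\vartheta_\ell=\ell^{-3}\vartheta(\cdot/\ell)$. For $X\in\R^3$ define
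\[
\phi_X(x,y)=\vartheta_\ell\big(X-\tfrac{x+y}2\big)\varphi(x-y),\qquad
B_X=\sum_{x,y}\phi_X(x,y)c_{y\dn}c_{x\up},\qquad
\sh_X=\frac{\sqrt g}\eps B_X .
\]
We often omit the index $X$. By Step 3, $B\Psi=\psi_x+o(\eps)$ for $|x-X|=O(\ell)$. By \eqref{apriori}, each vector $\sh^n\Psi$ is dilute.

The anticommutation relations give $\|[\sh,\sh^*]\|\le C\eps^{-2}\ell^{-3}=o(1)$ and $\|[\sh,c^*_{x\sigma}]\|\le C\eps^{-1}\ell^{-3}=o(\eps)$. In particular, every vector $\Phi$ satisfies
\begin{equation}\label{normal}
\|\sh\Phi\|^2\le\|\Phi\|\,\|\sh^*\sh\Phi\|\le\|\Phi\|\big(\|\sh^2\Phi\|+o(1)\|\sh\Phi\|\big).
\end{equation}
Thus an error $\Phi=o(\eps)$ remains $o(\eps)$ after multiplication by $\sh$, provided $\sh\Phi$ and $\sh^2\Phi$ are $O(\eps)$. By \eqref{apriori}, this applies to the errors in \eqref{pair} and \eqref{quasi}, once $\psi_x$ is replaced by $B\Psi$. For $\Xi\in\{\Psi,\sh\Psi\}$ and $|x-X|=O(\ell)$ we obtain
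\begin{equation}\label{quasi2}
c_{y\dn}c_{x\up}\Xi=\varphi(x-y)B\Xi+o(\eps),\qquad
c_{x\up}\Xi=\sum_y\varphi(x-y)c^*_{y\dn}B\Xi+o(\eps).
\end{equation}

With $Y=X-\frac{x+y}2$, equation \eqref{phi} gives
\begin{equation}\label{H2phi}
H_2\phi_X(x,y)=-\sum_{|e|=1}\varphi(x-y+e)\big[\vartheta_\ell(Y+\tfrac e2)+\vartheta_\ell(Y-\tfrac e2)-2\vartheta_\ell(Y)\big].
\end{equation}
Hence $\|H_{2n}\phi_X^{\otimes n}\|_1\le C\ell^{-2}$ for $n=1,2$. Here the interaction between two different pairs contributes only $O(\ell^{-3})$. By \eqref{weak},
\begin{equation}\label{slow}
|\langle\Xi,\Hh\sh^n\Psi\rangle|\le C\ell^{-2}\qquad\text{for dilute $\Xi$ and }n=1,2 .
\end{equation}

\emph{Step 5: The four-body correlation.} Let $\Psi_4(\bx)=c_{y_2\dn}c_{x_2\up}c_{y_1\dn}c_{x_1\up}\Psi$, and let $\Xi'$ be $\sh\Psi$ or $\sh^2\Psi$. For configurations $\bx$ of bounded diameter within distance $O(\ell)$ of $X$, we claim that
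\begin{equation}\label{four}
u(\bx):=\langle\Xi',\Psi_4(\bx)\rangle=W(\bx)\,\langle\Xi',B^2\Psi\rangle+o(\eps^2).
\end{equation}

The vectors $\Xi'$ and $\eps^{-2}\Psi_4(\bx)$ are dilute. So \eqref{weak} and \eqref{slow} give $\|H_4u\|_\infty\le C\eps^2\ell^{-2}$. Take $T=\eps^{-3/2}$, which is $o(\ell^2)$. Lemma~\ref{lem:gap} then shows that $u=e^{-TH_4}u+o(\eps^2)$.

By Lemma~\ref{lem:g}, it suffices to replace $u$ on the right by $W_0\langle\Xi',B^2\Psi\rangle$. Both functions are $O(\eps^2)$. By \eqref{heat4} we need only compare them on average over configurations consisting of two pairs of bounded size, located in a ball of radius $C'\sqrt T$ around $\bx$, for each fixed $C'$.

Accordingly, fix $a,a'\in\Z^3$, and let $A_z=c_{z+a,\dn}c_{z\up}$ and $A'_z=c_{z+a',\dn}c_{z\up}$ for $z$ in this ball. The vector $\Phi=(A_z-\varphi(a)B)\Psi$ is $o(\eps)$. Let $\mathcal D$ be the average of $A_{z'}'^*A'_{z'}$ over $z'$ in the ball. Separating the diagonal terms in $\mathcal D^2$ and using \eqref{apriori}, we find
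\[
\|\mathcal D\Phi\|^2\le C\eps^6+CT^{-3/2}\eps^4\le C\eps^6 .
\]
The average of $\|A'_{z'}\Phi\|^2$ equals $\langle\Phi,\mathcal D\Phi\rangle$, and is therefore $o(\eps^4)$. With \eqref{quasi2} it follows that, on average,
\[
A'_{z'}A_z\Psi=\varphi(a)\varphi(a')B^2\Psi+o(\eps^2).
\]
On these configurations $W_0$ equals $\varphi(a)\varphi(a')$, up to an exchange term whose average tends to zero. This proves \eqref{four}.

\emph{Step 6: The GP equation.} Let $\Xi\in\{\Psi,\sh\Psi\}$. Take the inner product of $\Xi$ with \eqref{hier} for $k=2$, and sum against $\phi_X$. By \eqref{H2phi} and \eqref{pair}, the term with $H_2$ is
\[
-D\langle\Xi,\Delta_XB_X\Psi\rangle+O(\eps^{3/2}\ell^{-2}+\eps\ell^{-3}),
\]
where $\Delta_X$ is the continuum Laplacian. This error is $o(\eps^3)$. For the interaction, \eqref{quasi2} and $\|\Psi_3\|\le C\eps^2$ give
\[
\langle\Xi,n_{y\up}\Psi_2(x,y)\rangle=-\sum_{y'}\varphi(y-y')\,\langle B\Xi,c_{y'\dn}c_{x\up}b_y\Psi\rangle+o(\eps^3).
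\]
We multiply by $U\phi_X(x,y)$ and sum. By \eqref{four} and \eqref{defg}, the result is $-\frac g2\langle B\Xi,B^2\Psi\rangle+o(\eps^3)$. The term with $n_{x\dn}$ contributes the same amount. Finally, $J_2(x,y)=\delta_{xy}\lambda_x\Psi/2M+O(\eps^4)$. Altogether,
\begin{equation}\label{GPweak}
\eps^{-2}\langle\Xi,(\Hh-D\Delta_X)\sh_X\Psi\rangle-\nu\langle\Xi,\sh\Psi\rangle+\langle\sh\Xi,\sh^2\Psi\rangle=j(X)\langle\Xi,\Psi\rangle+o(1),
\end{equation}
uniformly in $X$, with $j(X)=\frac g2\eps^{-4}\sum_x\vartheta_\ell(X-x)\lambda_x$.

First take $\Xi=\sh\Psi$, and put $\rho(X)=\|\sh_X\Psi\|^2$. By \eqref{normal}, $\|\sh^2\Psi\|\ge\rho-o(1)$. Since $\Hh\ge0$, the real part of \eqref{GPweak} gives
\begin{equation}\label{sub}
\eps^{-2}D\big(\|\nabla_X\sh_X\Psi\|^2-\tfrac12\Delta_X\rho\big)\le\nu\rho-\rho^2+|j|\sqrt\rho+o(1).
\end{equation}
The function $\rho$ is smooth and bounded. Evaluating \eqref{sub} at its approximate maxima, we see that $\bar\rho=\sup\rho$ satisfies
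\[
\bar\rho^{\,2}\le\bar\rho+\|j\|_\infty\sqrt{\bar\rho}+o(1).
\]
As $\|j\|_\infty\le\frac12+o(1)$, this implies $\sqrt{\bar\rho}<1.3$. If $j\to0$, it implies $\bar\rho\le1+o(1)$. This proves (a) and the bound used in Step 1.

In case (d), $\rho\to1$ locally uniformly on the scale $1/\eps$. Integrating \eqref{sub} against a test function on that scale shows that the gradient term tends to zero on average. Together with (b), this proves (d).

Finally take $\Xi=\Psi$, and write $\sh=\omega(\sh)+\gamma$. We have $\|\gamma\Psi\|^2=v_x+o(1)$ for $x=\lfloor X\rfloor$, and the same holds for $\|\gamma^*\Psi\|^2$. Inequality \eqref{normal} holds with $\gamma$ in place of $\sh$, and gives $\|\gamma^2\Psi\|^2\le C\|\gamma\Psi\|$. Therefore
\[
\langle\sh\Psi,\sh^2\Psi\rangle=|m_x|^2m_x+O(v_x^{3/4})+o(1).
\]
Now \eqref{GP} follows from \eqref{GPweak}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: Long-Range Order}\label{sec:lro}

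We return to the torus, with $L,\beta\ge L_1(\eps)$. For $r\ge1/\eps$, let $q_r$ be the probability distribution on $\Lambda$ proportional to $(1+|x|/r)^{-4}$. We write $q_r^y=q_r(\cdot-y)$, and abbreviate $q=q_{1/\eps}$ and $q^y=q^y_{1/\eps}$. A \emph{weight} is a convex combination of the functions $q_r^y$. Every weight $p$ satisfies
\begin{equation}\label{weight}
p_x\le C\eps^3,\qquad p_x\le(1+\eps|x-y|)^4\,p_y .
\end{equation}
We write $s(p)=\sum_xp_xs_x$.

\subsection{Order on the healing length}

Let $\lambda\ge0$ be weak, and let $p_1,p_2$ be weights. The commutators among the operators $s(p_i)$ and $s(p_j)^*$ are $O(\eps)$ in norm. Their joint moments in $\omega_\lambda$ are bounded, by normal ordering and Lemma~\ref{lem:mom}.

For $\zeta\in\C^2$, let $Q_\zeta$ be the Hermitian part of $\sum_i\bar\zeta_is(p_i)$. The functions $\zeta\mapsto\omega_\lambda(e^{iQ_\zeta})$ are equicontinuous, and their limit points are positive definite. By Bochner's theorem they converge, along a subsequence, to the characteristic function of a random vector $(a_1,a_2)\in\C^2$. All moments converge as well. We call its distribution the \emph{limit law} of $(s(p_1),s(p_2))$.

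\begin{Lemma}\label{lem:trial}
Let $K\ge c\,\eps^{3/2}$ and $\zeta\in\C^2$. For every point $(a_1,a_2)$ in the support of the limit law,
\[
F\big(\lambda+K(\zeta_1p_1+\zeta_2p_2)\big)-F(\lambda)\ge K\big(\re(\bar\zeta_1a_1+\bar\zeta_2a_2)-o(1)\big).
\]
\end{Lemma}

\begin{proof}
Write $\omega=\omega_\lambda$ and $p=\zeta_1p_1+\zeta_2p_2$. Let $Q$ be obtained from $Q_\zeta$ by replacing $s_x$ with
\[
\frac{\sqrt g}\eps\sum_{|y-x|\le1/\eps}\varphi(x-y)\,c_{y\dn}c_{x\up}.
\]
The annihilation and creation parts of $Q$ and $Q_\zeta$ are sums of even, exponentially localized terms of size $C|p_x|/\eps$. By \eqref{weight}, an iterated commutator that contains $n$ such sums, and possibly $H_\lambda$, has norm $O(\eps^{2n-3})$. With Theorem~\ref{thm:loc}(b), this gives $\|Q-Q_\zeta\|_\omega\to0$ and $\|[Q,Q_\zeta]\|\to0$. In particular, $Q$ and $Q_\zeta$ have the same limiting distribution.

We claim that $\mathcal C=[Q,[H_\lambda,Q]]$ satisfies $\|\mathcal C\|_\omega\le C\eps^2$. In normal order, $\mathcal C$ is a sum of monomials whose coefficients have total size $O(\eps)$. There are three kinds of terms.

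Those containing an annihilation operator contribute $O(\eps^2)$, since $\omega(n_{x\sigma})\le C\eps^2$. For the pure creation part $\mathcal C_+$ we have
\[
\|\mathcal C_+\|_\omega^2\le\|\mathcal C_+^*\|_\omega^2+\|[\mathcal C_+^*,\mathcal C_+]\|\le C\eps^4 .
\]
The constant term is $\frac g2\eps^{-2}\langle\phi,(H_2-\mu)\phi\rangle$, where $\phi(x,y)$ is $p_x\varphi(x-y)$ with the above cutoff. It is $O(\eps^2)$, because $\|H_2\phi\|_2\le C\eps\|\,|\zeta_1|p_1+|\zeta_2|p_2\|_2$ by \eqref{phi} and \eqref{weight}. This proves the claim.

Let $A=\Upsilon(Q)$, where $0\le\Upsilon\le1$ is a fixed smooth bump function, concentrated near $\re\sum\bar\zeta_ia_i$. Then $\omega(A^2)\ge c$. We use the identities $\omega(A[H_\lambda,A])=\frac12\omega([A,[H_\lambda,A]])$ and
\[
[e^{itQ},[H_\lambda,e^{it'Q}]]=-\int_0^t\!\!\int_0^{t'}e^{i(\alpha+\alpha')Q}\,\mathcal C\,e^{i(t+t'-\alpha-\alpha')Q}\,d\alpha'\,d\alpha .
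\]
Since $\|[Q,\mathcal C]\|\le C\eps^3$, we can move $\mathcal C$ to the right. Fourier inversion then gives $\omega(A[H_\lambda,A])\le C_\Upsilon\eps^2$. Similarly, $\omega(A(Q-Q_\zeta)A)\to0$.

Put $H'=H_\lambda-KQ_\zeta$. We have $\Tr e^{-\beta H'}\ge\Tr Ae^{-\beta H'}A$. Evaluate the right side in an eigenbasis of $H_\lambda$. Apply Jensen's inequality first to each term and then to the sum. This gives
\[
F(\lambda+Kp)-F(\lambda)\ge\frac{K\,\omega(AQ_\zeta A)-\omega(A[H_\lambda,A])}{\omega(A^2)}+\frac1\beta\log\omega(A^2).
\]
The lemma follows, since the support of $\Upsilon$ can be taken arbitrarily small.
\end{proof}

\begin{Lemma}\label{lem:local}
Let $\nu=1$ and $\omega=\omega_0$. Then $\|s_0\|_\omega\to1$ and $\|s(q)-s_0\|_\omega\to0$. The limit law of $s(q)$ is supported on the unit circle.
\end{Lemma}

\begin{proof}
First let $\nu\in[0,1]$, and take the constant source $\lambda=\alpha\eps^4$ with fixed $\alpha\in(0,1/g]$. Put $K=\eps^{3/2}$. Then $Kq\le o(1)\lambda$, so Lemma~\ref{lem:ineq}(b,c) gives $F(\lambda\pm iKq)-F(\lambda)\le o(K)$. By Lemma~\ref{lem:trial}, the limit law of $s(q)$ in $\omega_\lambda$ is supported on $\R$. Hence, by Lemma~\ref{lem:ineq}(b),
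\[
\sum_{x,y}q_xq_y\big(\omega_\lambda(s_x^*s_y)-m_xm_y\big)\le\omega_\lambda\big(s(q)^*s(q)-s(q)^2\big)\to0 .
\]
The terms on the left are non-negative, and they are equicontinuous on the scale $1/\eps$. Thus $\mathsf v=0$ in Theorem~\ref{thm:loc}(c). The constant $\mathsf m\ge0$ then solves $(\mathsf m^2-\nu)\mathsf m=g\alpha/2$, so $\mathsf m^2>\nu$.

Let $\mathsf p(\nu,\alpha)=g\eps^{-4}(\beta L^3)^{-1}\log\Tr e^{-\beta H_\lambda}$. This function is convex. By Theorem~\ref{thm:loc}, $\partial_\nu\mathsf p=\|s_0\|^2_{\omega_\lambda}+o(1)$ and $|\partial_\alpha\mathsf p|\le2g$. For $0<\nu_0<1$ it follows that
\[
\partial_\nu\mathsf p(1,0)\ge\frac{\mathsf p(1,0)-\mathsf p(\nu_0,0)}{1-\nu_0}\ge\nu_0-\frac{4g\alpha}{1-\nu_0}-o(1).
\]
Let $\alpha\to0$ and then $\nu_0\to1$. With Theorem~\ref{thm:loc}(a) we obtain $\|s_0\|_{\omega}\to1$. Theorem~\ref{thm:loc}(d) now gives $\|s(q)-s_0\|_\omega\to0$.

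The limit law of $s(q)$ in $\omega_0$ is rotation invariant and has second moment $1$. By Theorem~\ref{thm:loc}(a), $F(Kq)\le K(1+o(1))$. So Lemma~\ref{lem:trial} confines the law to the unit disc, and hence to the circle.
\end{proof}

\subsection{A resolvent identity}

From now on $\nu=1$. We call a source $\lambda$ \emph{small} if it is a positive multiple of a weight and $\|\lambda\|_\infty=o(\eps^4)$. In that case $0\le m(\lambda)\le1+o(1)$. By Lemma~\ref{lem:ineq}(b),
\begin{equation}\label{maxpr}
|\chi_\lambda f|\le(1+o(1))\,\|f/\lambda\|_\infty .
\end{equation}
We call a small source \emph{ordered} if $\sum_x\lambda_x|1-m_x(\lambda)|=o(\|\lambda\|_1)$. By convexity, $F(\lambda)\le\sum\lambda_xm_x(\lambda)$. A small source is therefore ordered as soon as
\begin{equation}\label{ordered}
F(\lambda)\ge(1-o(1))\|\lambda\|_1 .
\end{equation}

Let $\partial_\kappa$ denote the derivative with respect to $\lambda$ in a real direction $\kappa$.

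\begin{Lemma}\label{lem:res}
Let $\lambda$ be small, and let $f,f'$ be real with $|f|,|f'|\le C\lambda$. For every $\kappa$,
\begin{equation}\label{crude}
|\partial_\kappa\langle f',\chi_\lambda f\rangle|\le C\|\kappa\|_1 .
\end{equation}
If $\lambda$ is ordered and $|\kappa|\le C\lambda$, then
\begin{equation}\label{res}
\partial_\kappa\langle f',\chi_\lambda f\rangle=-\sum_x\kappa_x(\chi_\lambda f')_x(\chi_\lambda f)_x+o(\|\lambda\|_1),
\end{equation}
and, for each fixed $A$,
\begin{equation}\label{flat}
\sum_x\lambda_x\max_{|y-x|\le A/\eps}\big|(\chi_\lambda f)_x-(\chi_\lambda f)_y\big|=o(\|\lambda\|_1).
\end{equation}
\end{Lemma}

\begin{proof}
By polarization and scaling we may take $f'=f$ and $|f|\le\lambda$. Interchanging derivatives of $F$ gives
\[
\partial_\kappa\langle f,\chi_\lambda f\rangle=\sum_x\kappa_x\,\partial_t^2\re m_x(\lambda+itf)\big|_{t=0}.
\]
The derivatives on the right are uniformly bounded, by Lemma~\ref{lem:ineq}(d). This proves \eqref{crude}.

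Now let $\lambda$ be ordered. By \eqref{weight}, the local averages $\eps^3\sum_ye^{-\eps|x-y|}|1-m_y(\lambda)|$ tend to zero in mean with respect to $\lambda/\|\lambda\|_1$. It thus suffices to consider points $x=x_\eps$ at which they tend to zero, and to prove the pointwise forms of \eqref{res} and \eqref{flat} there.

Let $\mathsf m(X,t)$ and $\mathsf v(X,t)$ be the limits of Theorem~\ref{thm:loc}(c) around these points, for the sources $\lambda+itf$. By Lemma~\ref{lem:ineq}(d) and Vitali's theorem, they are bounded and analytic in $|t|<\frac12$, and the Taylor coefficients converge locally uniformly in $X$. The choice of $x_\eps$ gives $\mathsf m(X,0)=1$. Then $\mathsf v(X,0)=0$, by Theorem~\ref{thm:loc}(a).

The function $\mathsf v(X,\cdot)$ is even and non-negative on both axes. Its $t^2$ coefficient must therefore vanish, and $\mathsf v=O(t^4)$ uniformly in $X$. For real $t$ we have $\overline{\mathsf m(X,t)}=\mathsf m(X,-t)$, so
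\[
\mathsf m=1+it\,\theta+t^2a+O(t^3)
\]
with bounded real functions $\theta(X)$ and $a(X)$. The right side of \eqref{GP} is $O(|t|^3)$. Comparing coefficients, we find
\[
\Delta\theta=0,\qquad-D\Delta a+2a+\theta^2=0 .
\]
By Liouville's theorem $\theta$ is constant, which gives \eqref{flat}. The only bounded solution of the second equation is then $2a=-\theta^2$, which gives \eqref{res}.
\end{proof}

\subsection{Phase stiffness}

For $1/\eps\le r\le L/\eps$ and $y\in\Lambda$, let
\[
K_r=\eps^2r^{1/2},\qquad\lambda_{r,y}=K_r(q_r+q_r^y),\qquad f_{r,y}=K_r(q_r-q_r^y).
\]
These sources are small, since $\|\lambda_{r,y}\|_\infty\le C\eps^{9/2}$. Define
\[
S(r,y)=\frac1{2K_r}\langle f_{r,y},\chi_{\lambda_{r,y}}f_{r,y}\rangle .
\]
This number measures how easily the phases in two regions of size $r$ follow opposite twists. We first show that a bound on $S$ forces the two phases to agree in the state without sources.

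\begin{Lemma}\label{lem:align}
If $S(1/\eps,y)\le\frac12+o(1)$, then $\|s_0-s_y\|_{\omega_0}\to0$.
\end{Lemma}

\begin{proof}
Let $K=K_{1/\eps}=\eps^{3/2}$, and consider the limit law of $(s(q),s(q^y))$ in $\omega_0$. By Lemma~\ref{lem:local}, $|a_1|=|a_2|=1$ on its support. For fixed $\tau\in(0,1]$ let $\lambda_\tau=K(q+\tau q^y)$. Choose any point of the support. Lemmas~\ref{lem:ineq}(a) and~\ref{lem:trial} give
\[
F(\lambda_\tau)\ge F\big(K(a_1q+\tau a_2q^y)\big)\ge K(1+\tau-o(1)).
\]
So $\lambda_\tau$ is ordered.

Put $\sigma(\tau)=K\langle q^y,\chi_{\lambda_\tau}q^y\rangle$. By \eqref{res} and \eqref{flat}, $\sigma'=-\sigma^2+o(1)$. Moreover, $\sigma$ and $\sigma'$ are bounded on compact subsets of $(0,1]$. At $\tau=1$ we use $2Kq^y=\lambda_1-f_{1/\eps,y}$ and $\chi_{\lambda_1}\lambda_1=m$. This gives
\[
\sigma(1)=\tfrac12\big(1+S(1/\eps,y)\big)+o(1)\le\tfrac34+o(1).
\]
Solving the differential equation, we obtain $\sigma(\tau)\le(\tau+\frac13)^{-1}+o(1)\le3+o(1)$. By Lemma~\ref{lem:ineq}(a,c), for each fixed real $t$,
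\[
F(Kq+itKq^y)\le F(\lambda_\tau+itKq^y)\le K\big(1+\tau+\tfrac32t^2+o(1)\big).
\]

Let $\tau\to0$ and apply Lemma~\ref{lem:trial}. We find that $\re a_1+t\im a_2\le1+\frac32t^2$ on the support, for all $t$. The support is invariant under common rotations, so we may take $a_1=1$. Letting $t\to0$ from both sides shows that $\xi=\bar a_1a_2$ takes only the values $\pm1$.

It remains to exclude $\xi=-1$. By Theorem~\ref{thm:LY}, the polynomial $\omega_0(e^{ws(q)^*}e^{z_1s(q)+z_2s(q^y)})$ has no zeros when $w,z_1,z_2$ have positive real part. Differentiate twice in $w$, set $w=0$, and let $\eps\to0$. By gauge invariance, the result is one half of
\[
\mathbb E\big[\bar a_1^2(z_1a_1+z_2a_2)^2\big]=z_1^2+2\,\mathbb E[\xi]\,z_1z_2+z_2^2 .
\]
By the theorems of Gauss--Lucas and Hurwitz, this polynomial has no zeros with $\re z_i>0$. Its roots $z_1/z_2$ are thus real and negative, which requires $\mathbb E[\xi]\ge1$. So $a_1=a_2$ almost surely, and Lemma~\ref{lem:local} completes the proof.
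\end{proof}

\begin{prop}\label{prop}
For sufficiently small $\eps$, $S(r,y)\le\frac12$ for all $r$ and $y$.
\end{prop}

\begin{proof}
Suppose this fails along a sequence $\eps\to0$. Choose $(r,y)$ with $S(r,y)>\frac12$ and with $R=|y|$ minimal. Since $S(r,0)=0$, we have $R\ge1$. Write $K=K_r$, $\lambda=\lambda_{r,y}$ and $f=f_{r,y}$.

By \eqref{weight}, \eqref{maxpr} and \eqref{crude}, moving the second argument of $S$ by one lattice step changes $S$ by $O(\eps)$. The minimality of $R$ therefore gives
\begin{equation}\label{hyp}
S(r',y')\le\tfrac12+O(\eps)\qquad\text{for all $r'$ and all }|y'|\le R .
\end{equation}
In particular $S(r,y)\to\frac12$. Also $|f|\le C(R/r)\lambda$, so that $S(r,y)\le C(R/r)^2$. Hence $r\le CR$.

\emph{Step 1: The relevant sources are ordered.} Call a small source $\lambda'$ \emph{admissible} if $\lambda'\le C'\lambda$ and $\|\lambda'\|_1\ge K/C'$, for some $C'$ independent of $\eps$.

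By \eqref{hyp} and Lemma~\ref{lem:align}, $\|s_x-s_0\|_{\omega_0}\to0$ uniformly for $|x|\le R$. By translation invariance and the triangle inequality, this extends to $|x|\le AR$ for each fixed $A$. For admissible $\lambda'$, the weight $p=\lambda'/\|\lambda'\|_1$ has mass $O(1/A)$ outside that ball. Thus $\|s(p)-s_0\|_{\omega_0}\to0$, and the limit law of $s(p)$ is uniform on the unit circle. Lemma~\ref{lem:trial} gives \eqref{ordered} for $\lambda'$. So every admissible source is ordered.

\emph{Step 2: Dirichlet forms.} For real $\phi$ define
\begin{equation}\label{dir}
\E_{\lambda'}(\phi)=\frac12\sum_{x,x'}\lambda'_x\lambda'_{x'}\,\chi_{\lambda'}(x,x')\,(\phi_x-\phi_{x'})^2 .
\end{equation}
By Lemma~\ref{lem:ineq}(b), the coefficients are non-negative, and
\[
\E_{\lambda'}(\phi)=\sum_x\lambda'_xm_x\phi_x^2-\langle\lambda'\phi,\chi_{\lambda'}\lambda'\phi\rangle\le2\sum_x\lambda'_x\phi_x^2 .
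\]
For admissible $\lambda'$ and bounded $\phi$, Step 1 gives
\begin{equation}\label{dir2}
\E_{\lambda'}(\phi)=\sum_x\lambda'_x\phi_x^2-\langle\lambda'\phi,\chi_{\lambda'}\lambda'\phi\rangle+o(K).
\end{equation}

These forms increase with the source:
\begin{equation}\label{mono}
\E_{\lambda'}(\phi)\le\E_{\lambda'+\kappa}(\phi)+o(K)\qquad\text{for admissible $\lambda',\kappa$ and bounded $\phi$}.
\end{equation}
To see this, differentiate the two main terms of \eqref{dir2} along $\lambda_t=\lambda'+t\kappa$. The derivative is $O(K)$ by \eqref{crude}. For each $t>0$, \eqref{res} shows that it equals
\[
\sum_x\kappa_x\big(\phi-\chi_{\lambda_t}\lambda_t\phi\big)_x^2+o(K).
\]
Dominated convergence gives \eqref{mono}.

\emph{Step 3: A function of finite energy.} Let $\theta=\chi_\lambda f$, so that $|\theta|\le1+o(1)$. We claim that
\begin{equation}\label{finite}
\E_{\lambda'}(\theta)\le4K+o(K)\qquad\text{for every admissible }\lambda' .
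\end{equation}
The point is that the constant $4$ does not depend on $C'$.

Let $\lambda_t=\lambda+t\lambda'$ and $\theta_t=\chi_{\lambda_t}(f+t\lambda'\theta)$ for $0\le t\le1$. By \eqref{res},
\[
\partial_t\theta_t=\chi_{\lambda_t}\lambda'(\theta-\theta_t)+o(1)\qquad\text{in }L^1(\lambda/K).
\]
The operators $\chi_{\lambda_t}\lambda'$ are uniformly bounded on this space, by symmetry and \eqref{maxpr}. Since $\theta_0=\theta$, Gronwall's inequality gives $\theta_1=\theta+o(1)$. Equivalently,
\[
\theta-\chi_{\lambda_1}\lambda_1\theta=\chi_{\lambda_1}(f-\lambda\theta)+o(1).
\]
By \eqref{dir2} and \eqref{maxpr},
\[
\E_{\lambda_1}(\theta)=\langle\chi_{\lambda_1}\lambda_1\theta,f-\lambda\theta\rangle+o(K)\le\|f\|_1+\|\lambda\|_1+o(K)\le4K+o(K).
\]
Now \eqref{finite} follows from \eqref{mono}.

Extend $\theta$ periodically to $\Z^3$, and let $\Theta\in L^\infty(\R^3)$ be a weak-$*$ limit of the functions $X\mapsto\theta_{\lfloor rX\rfloor}$. For an even function $0\le\vartheta\in C_c^\infty(\R^3)$ with integral $1$, put
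\[
u(x)=r^{-3}\sum_{z\in\Z^3}\vartheta\big((x-z)/r\big)\,\theta_z .
\]
Then $u$ has Lipschitz constant $O(1/r)$, and $u(rX)\to\vartheta*\Theta(X)$ locally uniformly. Translations by $O(r)$ preserve admissibility. So \eqref{finite} and convexity give
\begin{equation}\label{finiteu}
\E_{\lambda'}(u)\le4K+o(K)\qquad\text{for every admissible }\lambda' .
\end{equation}

\emph{Step 4: Larger scales show that $\Theta$ is not constant.} The reflection $x\mapsto y-x$ preserves $\lambda$ and reverses $f$. Hence $\theta_{y-x}=-\theta_x$, and
\[
\sum_xq_r(x)\theta_x=S(r,y)\to\tfrac12 .
\]
Suppose that $\Theta$ is constant. It then equals $\frac12$. Thus $u\to\frac12$ within distance $O(r)$ of $0$, and $u\to-\frac12$ within distance $O(r)$ of $y$. In particular $R/r\to\infty$.

Fix $A\ge1$, and take $\lambda'=\lambda_{Ar,y}$ and $\phi=f_{Ar,y}/\lambda'$. Then $\sum\lambda'(\phi-2u)^2=o(K)$ and $\sum\lambda'\phi^2=2K_{Ar}+o(K)$. By \eqref{finiteu}, \eqref{dir2} and \eqref{hyp},
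\[
16K+o(K)\ge\E_{\lambda'}(\phi)=2K_{Ar}\big(1-S(Ar,y)\big)+o(K)\ge A^{1/2}K-o(K).
\]
This is false for large $A$. So $\Theta$ is not constant.

If $\eps r$ stayed bounded, \eqref{flat} would force $\Theta$ to be constant. We conclude that $\eps r\to\infty$.

\emph{Step 5: Smaller scales give a contradiction.} Choose $\vartheta$ so that $\vartheta*\Theta$ is not constant. After relabeling the axes, we may assume that $\partial_1(\vartheta*\Theta)(X_0)\neq0$ at some point $X_0$. With $x_0=\lfloor rX_0\rfloor$ and $x=(x^1,x^2,x^3)$, define
\[
V_1(x)=u\big(x_0+(x^1,x^2,x^3)\big)-u\big(x_0+(-x^1,x^2,x^3)\big).
\]
Define $V_2$ and $V_3$ from $V_1$ by exchanging $x^1$ with $x^2$ and $x^3$, respectively. The map $V=(V_1,V_2,V_3)$ has Lipschitz constant $O(1/r)$. The maps $V(r\,\cdot)$ converge locally uniformly to a smooth map whose derivative at $0$ is a nonzero multiple of the identity.

The class of admissible sources bounded by a multiple of $Kq_r$ is invariant under the lattice symmetries used here. For such sources, \eqref{finiteu} therefore gives
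\begin{equation}\label{finiteV}
\sum_{j=1}^3\E_{\lambda'}(V_j)\le48K+o(K).
\end{equation}

Fix a large integer $n$. In what follows, the constants $c_0$, $\delta$ and $C$ do not depend on $n$. By the inverse function theorem, for small $\eps$ there are $2n^3$ lattice points $x_i^\pm$, with $|x_i^\pm|\le\min(r,R/2)$, whose images under $V$ are at least $2c_0/n$ apart. Let
\[
\phi_i=\Big(1-\frac n{c_0}\big|V-V(x_i^+)\big|\Big)_+-\Big(1-\frac n{c_0}\big|V-V(x_i^-)\big|\Big)_+,\qquad i=1,\dots,n^3 .
\]
At each point at most one of these $2n^3$ bumps is nonzero. Hence
\begin{equation}\label{lip}
\sum_i|\phi_i(x)-\phi_i(x')|^2\le Cn^2\,|V(x)-V(x')|^2 .
\end{equation}

Let $r'=\delta r/n$, where $\delta>0$ is small. By Step 4, $r'\ge1/\eps$ for small $\eps$. Put
\[
\lambda_i=K_{r'}\big(q_{r'}^{x_i^+}+q_{r'}^{x_i^-}\big),\qquad
\widetilde\phi_i=K_{r'}\big(q_{r'}^{x_i^+}-q_{r'}^{x_i^-}\big)/\lambda_i .
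\]
The points $x_i^\pm$ are at least $cr/n$ apart. The function $\phi_i$ has Lipschitz constant $O(n/r)$ and equals $\pm1$ at $x_i^\pm$. So, as $\delta\to0$,
\[
K_{r'}^{-1}\sum\lambda_i\widetilde\phi_i^{\,2}\to2,\qquad
K_{r'}^{-1}\sum\lambda_i(\widetilde\phi_i-\phi_i)^2\to0,
\]
uniformly in $n$ and $i$. Since $|x_i^+-x_i^-|\le R$, we can apply \eqref{hyp} and \eqref{dir2} to $\widetilde\phi_i$. It follows that we can fix $\delta$ such that $\E_{\lambda_i}(\phi_i)\ge\frac12K_{r'}$ for all $i$, once $\eps$ is small.

Finally, let $\lambda'=\sum_i\lambda_i$. For fixed $n$ this source is admissible and bounded by a multiple of $Kq_r$. We use \eqref{mono}, then \eqref{lip} with the positivity of the coefficients in \eqref{dir}, and then \eqref{finiteV}. This gives
\[
\frac{n^3}2\Big(\frac\delta n\Big)^{1/2}K\le\sum_i\E_{\lambda_i}(\phi_i)\le\sum_i\E_{\lambda'}(\phi_i)+o(K)\le Cn^2K+o(K).
\]
Letting $\eps\to0$ yields $n^{5/2}\le Cn^2$, which is false for large $n$.
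\end{proof}

We can now prove Theorem~\ref{thm:main}. Take $\eps=\sqrt\mu$ and $L_0(\mu)=L_1(\eps)$. Proposition~\ref{prop} and Lemma~\ref{lem:align} give $\max_y\|s_0-s_y\|_{\omega_0}\to0$, and Lemma~\ref{lem:local} gives $\|s_0\|_{\omega_0}\to1$. Thus
\[
\max_{x,x'\in\Lambda}\big|\langle s_x^*s_{x'}\rangle-1\big|\to0\qquad(\mu\to0),
\]
uniformly in $L,\beta\ge L_0(\mu)$. By Theorem~\ref{thm:loc}(b), this implies \eqref{density} and \eqref{odlro} for finite $\beta$. Since the bounds are uniform, we may let $\beta\to\infty$ at fixed $L$. \qed

\end{document}
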